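\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Einf}{\mathbb{E}_\infty}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Def}{Def}
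\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[Descent and vanishing via Euler characteristics]{Chromatic descent and vanishing in algebraic $K$-theory via Euler characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a more elementary proof of the descent and vanishing theorems of
Clausen--Mathew--Naumann--Noel for telescopically localized algebraic
$K$-theory. Both follow from the existence of a finite $C_p^{n+2}$-spectrum
which is $K(n)$-acyclic and whose geometric fixed points have nonzero Euler
characteristic. The proof uses neither trace methods nor induction on the
height. For $L_n^f$-local categories, it needs nothing about $K$-theory beyond
additivity and products.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we reduce the main results of \cite{CMNN24} to a statement about
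finite complexes with a group action, which we then prove directly. Fix a prime
$p$, and let $T(n)$ be a telescope of height $n$ at $p$, with $T(0)=\Sph[1/p]$.

The $K$-theory of an ordinary commutative ring is $T(n)$-acyclic for $n\geq 2$
by a theorem of Mitchell \cite{Mit90}, and its $T(1)$-localization satisfies
Galois descent by work going back to Thomason \cite{Tho85}. The redshift
conjectures of Ausoni--Rognes \cite{AR08} predict analogs for ring spectra of
any height. Clausen--Mathew--Naumann--Noel proved the following two theorems,
which we state in their strongest form \cite[Th.~4.12]{CMNN24}.

\begin{theorema}\label{thmA}
Let $R$ be a $T(n)$-acyclic $\Einf$-ring, where $n\geq 0$. Then
$L_{T(m)}K(R)=0$ for every $m\geq n+1$.
\end{theorema}

\begin{theorema}\label{thmB}
Let $R$ be an $\Einf$-ring such that $R^{tC_p}$ is $T(n)$-acyclic, where
$n\geq 0$, and write $L=L_{T(n+1)}$. Let a finite $p$-group $G$ act
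$R$-linearly on an $R$-linear idempotent-complete stable $\infty$-category
$\cC$, and let $E$ be an additive invariant of such categories, for instance
$K$-theory. Then all of the natural maps
\begin{equation}\label{chain}
L\bigl(E(\cC)_{hG}\bigr)\to LE(\cC_{hG})\to LE(\cC^{hG})\to
L\bigl(E(\cC)^{hG}\bigr)\to \bigl(LE(\cC)\bigr)^{hG}
\end{equation}
are equivalences.
\end{theorema}

The essential case of both theorems concerns the finite localization
$L_n^{p,f}=L_{T(0)\oplus\dots\oplus T(n)}$.

\begin{theorema}\label{thmC}
Let $\cC$ be an idempotent-complete stable $\infty$-category with
$L_n^{p,f}$-local mapping spectra, where $n\geq0$. Then $K(\cC)$ is
$T(m)$-acyclic for $m\geq n+2$, and the maps \eqref{chain} are equivalences for
every action of a finite $p$-group on $\cC$.
\end{theorema}

In \cite{CMNN24}, Theorem~\ref{thmC} is proved by an induction on the height
which alternates between descent and vanishing. Each step controls the assembly
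map for a group ring $R[C_p]$. This uses the Dundas--Goodwillie--McCarthy theorem
\cite{DGM13}, a computation of topological cyclic homology by
Hesselholt--Nikolaus \cite{HN19}, Mitchell's theorem, and the invariance of
$T(1)$-local $K$-theory of rings under inverting $p$ \cite{BCM20}. Each step
also uses a theorem of Hahn \cite{Hah16} and a theorem of
Land--Mathew--Meier--Tamme \cite{LMMT24}. Ben-Moshe \cite{BM26} recently found
a second proof of the vanishing half of Theorem~\ref{thmC}. It is again
inductive, and rests on the Lichtenbaum--Quillen theorem of Hahn--Wilson
\cite{HW22} and on unpublished work of Burklund--Clausen--Levy.

Our proof of Theorem~\ref{thmC} uses none of these results. For
Theorems~\ref{thmA} and~\ref{thmB} we keep two of them, those of Hahn and of
Land--Mathew--Meier--Tamme. Their only role is to show that an object which is
zero in the setting of Theorem~\ref{thmC} can still be ignored in general.
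The new ingredient is the following.

\begin{theorema}\label{thmD}
For each $n\geq -1$ there is a finite $G$-spectrum $X_n$, for $G=C_p^{n+2}$,
whose underlying spectrum is $L_n^{p,f}$-acyclic and whose geometric fixed
points $\Phi^GX_n$ have nonzero Euler characteristic.
\end{theorema}

For $R=L_n^{p,f}\Sph$ we have $R\otimes X_n=0$. Counting cells, we find that in
$K_0(\Fun(BG,\Perf(R)))$ a nonzero integer is a sum of classes induced from
proper subgroups. Such a relation is called \emph{Swan induction} in
\cite{CMNN24}, where it is shown to imply vanishing. It is established there for
several ring spectra, including $KU$ and Morava $E$-theory at the prime $2$, but
not for $L_n^{p,f}\Sph$ with $n\geq1$. We will see that the same relation also implies
descent, one height lower: write $G=C_p\times C_p^{n+1}$, and use only the second
factor to measure the height. As a byproduct, Theorem~\ref{thmD} settles the
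conjecture of \cite{CMNN24} on Swan induction for Morava $E$-theory at odd
primes (Remark~\ref{swan}).

The closest earlier work to Theorem~\ref{thmD} is that of Kuhn--Lloyd
\cite{KL20}. They use idempotents of J.~Smith to turn a $G$-complex with small
Morava $K$-theory into an acyclic one with nontrivial fixed points, and they
apply this to lens spaces and real projective spaces of representations. We use
their method while keeping track of Euler characteristics. At $p=2$, the
projective space of the real regular representation then suffices. At odd primes
lens spaces do not help, because their fixed sets have Euler characteristic
zero. We instead approximate homotopy orbits by finite complexes, and apply this
repeatedly to projective representations.

\subsection*{Conventions}
We set $L_{-1}^{p,f}=0$. Small stable $\infty$-categories are assumed
idempotent-complete, and $K$ is connective $K$-theory. An \emph{additive
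invariant} is a functor $E$ from $R$-linear categories to spectra which
preserves filtered colimits and splits semiorthogonal decompositions. It comes
with natural products $K(\cC)\otimes E(\cD)\to E(\cC\otimes_R\cD)$, and in
particular takes values in $K(R)$-modules \cite{BGT13,HSS17}.

A genuine $G$-spectrum is \emph{finite} if it is built from orbits by finitely
many shifts and cofibers; retracts are not allowed. For such an $X$ and
$H\subseteq G$, we write $\chi_H(X)$ for the Euler characteristic of $\Phi^HX$.
This is additive and multiplicative in $X$, and $\chi_G(X)$ is the signed number
of cells of type $G/G$. Homology theories are applied to underlying spectra, and
pointed spaces are identified with their suspension spectra. We write
$\mathbb{D}X$ for the dual of $X$, and abbreviate $C_p$ to $C$.

\section{Review of chromatic inputs}

In this section, we state the chromatic results that we quote, and record two
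consequences for $\Einf$-rings.

\begin{theorem}\label{basic}
Let $m\geq1$.
\begin{enumerate}
\item {\rm(\cite{Rav84,HS98}; see also \cite[Lem.~2.3]{LMMT24})} A finite
$K(m)$-acyclic spectrum is $T(i)$-acyclic for $1\leq i\leq m$. A ring spectrum is
$K(m)$-acyclic if and only if it is $T(m)$-acyclic.
\item {\rm(\cite{Kuh04})} If a finite group $G$ acts on a spectrum $M$, then the
norm $L_{T(m)}(M_{hG})\to (L_{T(m)}M)^{hG}$ is an equivalence.
\item {\rm(\cite{MNN15})} A rationally trivial $\Einf$-ring is $K(m)$-acyclic.
\end{enumerate}
\end{theorem}

Let $E_m$ be Morava $E$-theory. Recall that if $\Lambda$ is a $K(m)$-local
$\Einf$-algebra over $E_m$, then
$\Lambda^{BC_p^j}\simeq E_m^{BC_p^j}\otimes_{E_m}\Lambda$ is a free
$\Lambda$-module of rank $p^{mj}$ \cite[Sec.~5]{HKR00}, \cite[Sec.~8]{HS99}.
The following rank count is the one from \cite[Sec.~6]{CMNN24}.

\begin{lemma}\label{count}
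Let $\Lambda$ be an $\Einf$-ring and $A=C_p^m$, with $m\geq1$. If a nonzero
integer is a sum of transfers from proper subgroups in $\Lambda^0(BA)$, then
$L_{T(m)}\Lambda=0$.
\end{lemma}

\begin{proof}
The hypothesis passes to $\Lambda'=L_{K(m)}(E_m\otimes\Lambda)$. The image of a
transfer is an ideal, so the sum of the transfers from the maximal subgroups of
$A$ is rationally surjective. Its source and target are free over
$\pi_0\Lambda'$, of ranks
\[
\frac{p^m-1}{p-1}\,p^{m(m-1)}<p^{m^2}.
\]
Hence $\pi_0\Lambda'\otimes\mathbb{Q}=0$, and $\Lambda'=0$ by
Theorem~\ref{basic}(3). Thus $\Lambda$ is $K(m)$-acyclic, and so $T(m)$-acyclic.
\end{proof}

The rest of this section is not needed for Theorems~\ref{thmC} and~\ref{thmD}.

\begin{theorem}[{Hahn \cite[Th.~1.1]{Hah16}}]\label{hahn}
For $n\geq 0$, a $T(n)$-acyclic $\Einf$-ring is $T(n+1)$-acyclic.
\end{theorem}

\begin{theorem}[{Land--Mathew--Meier--Tamme \cite[Th.~A]{LMMT24}}]\label{lmmt}
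If $m\geq1$ and $B$ is an $\mathbb{E}_1$-ring with $L_m^{p,f}B=0$, then
$L_{T(m)}K(B)=0$.
\end{theorem}

Theorem~\ref{lmmt} belongs to the part of \cite{LMMT20} which is independent of
\cite{CMNN24}. We do not use the full purity theorem. The next consequence of
Hahn's theorem appears, with the same proof, in \cite[Sec.~4]{CMNN24} and
\cite[Sec.~4]{Hah16}.

\begin{lemma}\label{blue}
If $R$ is an $\Einf$-ring and $R^{tC}$ is $T(n)$-acyclic, then $R$ is
$T(n+1)$-acyclic.
\end{lemma}

\begin{proof}
Put $\Lambda=L_{K(n+1)}(E_{n+1}\otimes R)$ and
$F=E_{n+1}/(u_0,\dots,u_{n-1})[u_n^{-1}]$, where $u_0=p$. In the rest of the
proof, tensor products are over $E_{n+1}$. The ring $\pi_*F$ is a graded field,
and an $E_{n+1}$-module $M$ is $T(n)$-acyclic exactly when $F\otimes M=0$. Over
$\pi_0F$, the Weierstrass polynomial of the $p$-series has degree $p^{n+1}$ and
vanishes only to order $p^n$ at the origin. Since the Tate construction inverts
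the coordinate, $F\otimes E_{n+1}^{tC}$ is nonzero, and so has $F$ as a
retract. Therefore $F\otimes\Lambda$ is a retract of
$F\otimes E_{n+1}^{tC}\otimes\Lambda\simeq F\otimes\Lambda^{tC}$, which vanishes
because $\Lambda^{tC}$ is an $R^{tC}$-module. Theorem~\ref{hahn} now gives
$\Lambda=0$, and we conclude by Theorem~\ref{basic}(1).
\end{proof}

\section{Vanishing and descent; proofs of Theorems~\ref{thmA}, \ref{thmB} and~\ref{thmC}}

In this section, we deduce the $K$-theoretic results from Theorem~\ref{thmD}.
That theorem is proved independently in Section~\ref{complexes}.

\begin{construction}[Classes of representations]\label{classes}
Let $\cD$ be a small stable $\infty$-category and $A$ a finite group. Composing
a functor $W\colon BA\to\cD$ with $\cD^{\simeq}\to\Omega^\infty K(\cD)$ gives a
class $[W]\in K(\cD)^0(BA)$. By the additivity theorem, $[W]$ is additive in
cofiber sequences. Since $\cD^{\simeq}\to\Omega^\infty K(\cD)$ is a map of
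$\Einf$-monoids under direct sum, induction from a subgroup corresponds to the
transfer.
\end{construction}

\begin{lemma}\label{null}
Let $w\in\cD$ be the underlying object of $W$, and let $m\geq1$. If
$L_m^{p,f}\End(w)=0$, then $[W]$ maps to zero in $(L_{T(m)}K(\cD))^0(BA)$.
\end{lemma}

\begin{proof}
The functor $W$ lands in the thick subcategory $\Perf(\End(w))$ generated by
$w$, whose $K$-theory is $T(m)$-acyclic by Theorem~\ref{lmmt}.
\end{proof}

If $X$ is a finite $G$-spectrum and $R$ is an $\Einf$-ring, then a cell
structure on $X$ provides integers $a_H$ with
\begin{equation}\label{cells}
[R\otimes X]=\chi_G(X)\,[R]+\sum_{H\subsetneq G}a_H\,[R\otimes G/H_+]
\quad\text{in } K_0\bigl(\Fun(BG,\Perf(R))\bigr).
\end{equation}

\subsection{Vanishing}

\begin{proposition}\label{vanishing}
Let $m\geq 1$. Suppose that either $R=L_n^{p,f}\Sph$ with $n\leq m-2$, or $R$ is
a $T(m-1)$-acyclic $\Einf$-ring. Then $L_{T(m)}K(R)=0$.
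\end{proposition}

\begin{proof}
Let $G=C_p^m$ and $X=X_{m-2}$. We claim that $[R\otimes X]$ vanishes in
$(L_{T(m)}K(R))^0(BG)$. In the first case $R\otimes X=0$. In the second case, the
endomorphism ring $R\otimes X\otimes\mathbb{D}X$ is $T(i)$-acyclic for
$i\leq m-2$ because $X$ is, and for $i=m-1,m$ because $R$ is
(Theorem~\ref{hahn}). So Lemma~\ref{null} applies.

By \eqref{cells}, the nonzero integer $\chi_G(X)$ is therefore a sum of
transfers from proper subgroups. Now apply Lemma~\ref{count}.
\end{proof}

\subsection{Descent}

We first recall the maps in \eqref{chain}. For $b\in BG$, the evaluation functor
$b^*\colon\cC^{hG}\to\cC$ has a two-sided adjoint $b_!$, given by induction.
Since $\mathrm{Ind}(\cC_{hG})\simeq\mathrm{Ind}(\cC)^{hG}$
\cite[Sec.~5.5.3, 5.5.7]{Lur09}, the category $\cC_{hG}$ is the thick
subcategory of $\cC^{hG}$ generated by the image of $b_!$. Let $\cD$ be either
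$\cC_{hG}$ or $\cC^{hG}$. As $b$ varies, the functors $b_!$ and $b^*$ give maps
\[
E(\cC)_{hG}\xrightarrow{\ \tr\ }E(\cD)\xrightarrow{\ \res\ }E(\cC)^{hG}.
\]
Their composite is the norm, because $(b')^*b_!$ is naturally the sum of the
transport functors along all paths from $b$ to $b'$, and $E$ preserves finite
sums. By Theorem~\ref{basic}(2), $\tr$ is thus split injective after telescopic
localization, as observed by Malkiewich \cite{Mal17}. It remains to make it
surjective.

Let $\cR=\Fun(BC,\Perf(R))$, and let $\rho$ be the composite
\[
\rho\colon \Sph_{hC}\to K(R)_{hC}\xrightarrow{\ \tr\ }K(\cR).
\]
As an element of $K(\cR)^0(BC)$, this is the class of the functor
$b\mapsto b_!R$, that is, of $R\otimes C_+$ with its two translation actions.

\begin{proposition}\label{key}
Let $n\geq0$ and $L=L_{T(n+1)}$. Suppose that either $R=L_n^{p,f}\Sph$, or $R$ is
an $\Einf$-ring with $L_{T(n)}(R^{tC})=0$. Then there is
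$s\in\pi_0L(\Sph_{hC})$ with $\rho(s)=1$ in $\pi_0LK(\cR)$.
\end{proposition}

\begin{proof}
Put $Q=LK(\cR)$ and consider
\[
L(K(R)_{hC})\xrightarrow{\ \tr\ }Q\xrightarrow{\ \res\ }(LK(R))^{hC}.
\]
The first map is $Q$-linear by the projection formula, the second is a ring map,
and the composite is an equivalence. Hence $\pi_0Q$ is the direct sum of the
ideals $\operatorname{im}(\tr)$ and $\ker(\res)$, and the latter is generated by
an idempotent $\epsilon$. The $\Einf$-ring $\Lambda=Q[\epsilon^{-1}]$ is a
retract of $Q$, so it is $T(n+1)$-local. Since $\epsilon$ acts by zero on the
source of $\tr$, the class $\rho$ vanishes in $\Lambda^0(BC)$.

It suffices to prove that $\Lambda=0$. Indeed, $\res$ is then injective on
$\pi_0$, and we can take for $s$ the element whose norm is
$1\in\pi_0(L\Sph)^{hC}$.

Let $A=C_p^{n+1}$ and $G=C\times A$. Put $X=X_n\otimes X_{n-1}$, where $G$ acts
on the second factor through $A$. Then $\chi_G(X)\neq0$. Regard $R\otimes X$ as a
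functor $BA\to\cR$. We claim that its class vanishes in $Q^0(BA)$.

If $R=L_n^{p,f}\Sph$, then $R\otimes X=0$. In the other case we apply
Lemma~\ref{null} with $m=n+1$. The endomorphism ring in question sits in a
cofiber sequence
\[
(R\otimes X\otimes\mathbb{D}X)_{hC}\to(R\otimes X\otimes\mathbb{D}X)^{hC}\to
(R\otimes X_n\otimes\mathbb{D}X_n)^{tC}\otimes X_{n-1}\otimes\mathbb{D}X_{n-1}.
\]
All three terms are $R$-modules, hence $T(n+1)$-acyclic by Lemma~\ref{blue}. The
left term is $L_n^{p,f}$-acyclic because $X_n$ is. The right term is
$L_{n-1}^{p,f}$-acyclic because $X_{n-1}$ is, and $T(n)$-acyclic because it is an
$R^{tC}$-module. This proves the claim.

Now read \eqref{cells} in $\Lambda^0(BA)$, and let $H\subsetneq G$. If $H$
surjects onto $A$, then it is the graph of a homomorphism $A\to C$. In this case
$[R\otimes G/H_+]$ is a pullback of $\rho$ along a map $BA\to BC$, and so
vanishes. Otherwise $H\subseteq C\times A'$ for some $A'\subsetneq A$, and
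$[R\otimes G/H_+]$ is a transfer from $A'$. Thus $\chi_G(X)$ is a sum of
transfers from proper subgroups of $A$, and $\Lambda=0$ by Lemma~\ref{count}.
\end{proof}

\begin{proposition}\label{descent}
For $R$ as in Proposition~\ref{key}, the conclusion of Theorem~\ref{thmB} holds.
\end{proposition}

\begin{proof}
We show that the following maps are equivalences, where $M$ is any
$K(R)$-module with $G$-action:
\begin{equation}\label{three}
L(E(\cC)_{hG})\to LE(\cC_{hG}),\qquad
LE(\cC^{hG})\to(LE(\cC))^{hG},\qquad
L(M^{hG})\to(LM)^{hG}.
\end{equation}
This accounts for all the maps in \eqref{chain} but the second. That one is then
an equivalence too, since the composite of all four is the norm. If
$C\trianglelefteq G$, then orbits and fixed points for $G$ can be formed by first
using $C$ and then $G/C$. By induction on $|G|$, we may therefore assume $G=C$.

Let $\cD$ be $\cC_{hC}$ or $\cC^{hC}$. It is an $\cR$-module, and
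$(b_!R)\otimes y\simeq b_!b^*y$ naturally in $y\in\cD$ and $b\in BC$. So the
composite
\[
\Sph_{hC}\otimes E(\cD)\xrightarrow{\rho\otimes1}K(\cR)\otimes E(\cD)\to E(\cD)
\]
factors through $\tr\colon E(\cC)_{hC}\to E(\cD)$. After applying $L$, this
composite has the section $s\otimes1$. Hence $L(\tr)$ is split surjective as well
as split injective, so it is an equivalence. It follows that
$LE(\cD)\to(LE(\cC))^{hC}$ is an equivalence as well. This handles the first two
maps in \eqref{three}.

Finally, the ring map $K(\cR)\to K(R)^{hC}\to K(R)^{tC}$ annihilates $\rho$, as
$\res\circ\tr$ is the norm. Since $\rho(s)=1$, we get $L(K(R)^{tC})=0$. The
spectrum $M^{tC}$ is a module over $K(R)^{tC}$, so $L(M^{tC})=0$, and
$L(M^{hC})\simeq L(M_{hC})\simeq(LM)^{hC}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmA}, \ref{thmB} and~\ref{thmC}]
Theorem~\ref{thmA} follows from Proposition~\ref{vanishing} and
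Theorem~\ref{hahn}, and Theorem~\ref{thmB} is contained in
Proposition~\ref{descent}. Since $L_n^{p,f}$ is smashing, a category as in
Theorem~\ref{thmC} is canonically $L_n^{p,f}\Sph$-linear, as is any group action
on it. In particular $K(\cC)$ is a $K(L_n^{p,f}\Sph)$-module. So
Theorem~\ref{thmC} follows from the case $R=L_n^{p,f}\Sph$ of the same two
propositions.
\end{proof}

\section{Acyclic complexes with fixed points; proof of Theorem~\ref{thmD}}\label{complexes}

In this section, we construct the spectra $X_n$. No algebraic $K$-theory is
involved. We take $X_{-1}=\Sph$, and obtain $X_0$ from the Brauer relation for
$C_p^2$.

\begin{example}[Height zero]\label{zero}
For a finite $G$-set $T$, let $\overline{T}$ be the fiber of
$\Sigma^\infty_+T\to\Sph$. For $G=C_p^2$, let $X_0$ be the cofiber of
$\overline{G}\to\bigoplus_H\overline{G/H}$, where $H$ runs over the $p+1$
subgroups of order $p$. On homology with coefficients in
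$\mathbb{Z}[1/p,\zeta_p]$, this map is an isomorphism, since each nontrivial
character of $G$ factors through exactly one $G/H$. So $X_0[1/p]=0$, while
$\chi_G(X_0)=-(p+1)+1=-p$.
\end{example}

From now on $n\geq1$ and $G=C_p^{n+2}$.

\subsection{From small complexes to acyclic ones}

For a finite $p$-local spectrum $Y$, put $h(Y)=K(n)_*Y$ if $p$ is odd. If $p=2$,
let $h(Y)$ be the homology of $H_*(Y;\mathbb{F}_2)$ with respect to the Milnor
primitive $Q_n$. In both cases $h$ is an additive symmetric monoidal functor to
vector spaces over a graded field, and $h(Y)=0$ implies $K(n)_*Y=0$. For $p=2$,
the latter holds because $v_nQ_n$ is the first differential in the
Atiyah--Hirzebruch spectral sequence.

The next result is the argument of \cite{KL20}, based on Smith's construction
\cite[App.~C]{Rav92}, with an Euler characteristic in place of a dimension.

\begin{proposition}\label{smith}
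Suppose that some finite $G$-spectrum $Y$ satisfies $|\chi_G(Y)|>\dim h(Y)$. Then
Theorem~\ref{thmD} holds for $n$.
\end{proposition}

\begin{proof}
Let $d_0$ and $d_1$ be the even and odd dimensions of $h(Y)$, and put
$a=d_0+d_1+1$. After suspending $Y$ if necessary, we have $t=\chi_G(Y)\geq a$.
Let $\lambda$ be the partition with rows $\lambda_i=(p-1)(a+1-i)$ for
$1\leq i\leq a$, and let $N=|\lambda|$. A box of leg length $l$ has arm length
$(p-1)l+u$ with $0\leq u\leq p-2$, so its hook length $pl+u+1$ is prime to $p$.
Dividing the Young symmetrizer by the product $\eta$ of the hook lengths thus
gives an idempotent $e\in\mathbb{Z}_{(p)}[\Sigma_N]$. It splits off a summand
$Y'=eY_{(p)}^{\otimes N}$ in $p$-local $G$-spectra.

By the hook-content formula, applied to the rational homology of $\Phi^GY$,
\[
\chi_G(Y')=\frac1\eta\prod_{(i,j)\in\lambda}(t+j-i)>0.
\]
On the other hand, $\lambda$ contains the box $(d_0+1,d_1+1)$. Hence
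$eV^{\otimes N}=0$ for a graded rational vector space $V$ of even and odd
dimensions $d_0$ and $d_1$ \cite[Cor.~1.9]{Del02}. The same then holds for a free
graded $\mathbb{Z}_{(p)}$-module of these ranks, and so, by base change, for
$h(Y)$. Thus $K(n)_*Y'=0$.

It remains to find an integral model. The $p$-local orbits have connective
mapping spectra. The ring $\pi_0\End(G/H_+)_{(p)}$ is the group ring of $G/H$
over the $p$-local Burnside ring of $H$, and is local because $G$ is a
$p$-group. So finite sums of $p$-local orbits are closed under retracts. These
two facts imply that the stable subcategory generated by the $p$-local orbits is
closed under retracts \cite[Th.~4.3.2, Lem.~5.2.1]{Bon10}, so it contains $Y'$.
Clearing denominators in the attaching maps gives a finite $G$-spectrum $Y''$
with $Y''_{(p)}\simeq Y'$. Now put $X_n=Y''\otimes X_0$, where $G$ acts on $X_0$
through a surjection onto $C_p^2$. The first factor is $T(i)$-acyclic for
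$1\leq i\leq n$ by Theorem~\ref{basic}(1), the second is $T(0)$-acyclic, and
$\chi_G(X_n)=-p\chi_G(Y')\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD} for $p=2$]
Let $Y=\PP(\mathbb{R}[G])_+$. The fixed lines are the $2^{n+2}$ characters of
$G$, so $\chi_G(Y)=2^{n+2}$. The cohomology of $Y$ is
$\mathbb{F}_2[w]/(w^{2^{n+2}})$, and $Q_nw=w^{2^{n+1}}\neq0$. So
$\dim h(Y)<2^{n+2}$, and Proposition~\ref{smith} applies.
\end{proof}

\subsection{Finite approximations to homotopy orbits}

For the rest of the construction $p$ is odd. Put $q=p^n$ and
$k_n(X)=\dim_{K(n)_*}K(n)_*X$. The letter $A$ denotes an elementary abelian
$p$-group.

\begin{definition}[A seminorm on the Burnside ring]
Let $\cM(A)$ be the space of real functions on the set of subgroups of $A$. It is
spanned by the functions $\chi(X)\colon H\mapsto\chi_H(X)$ of finite $A$-spectra,
since those of the orbits form a basis. For $f\in\cM(A)$, put
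\[
\|f\|=\inf\Bigl\{\sum_i|a_i|\,k_n(Y_i)\ :\ f=\sum_ia_i\chi(Y_i)\Bigr\},
\]
where the $a_i$ are real and the $Y_i$ are finite $A$-spectra. This is a seminorm
on a finite-dimensional space, and hence is continuous.
\end{definition}

\begin{definition}[Deflation]
For $H\subseteq A$ and a homomorphism $\varphi\colon H\to C$, let
$\Gamma_\varphi\subseteq A\times C$ be the graph. Define
$\Def\colon\cM(A\times C)\to\cM(A)$ by
\begin{equation}\label{def}
(\Def f)(H)=\frac1p\sum_{\varphi\colon H\to C}f(\Gamma_\varphi)
+\Bigl(q-\frac{|H|}{p}\Bigr)f(H\times C).
\end{equation}
\end{definition}

This operation counts the cells of $C$-homotopy orbits, with each copy of $BC$
weighted by its $K(n)$-Euler characteristic $q$, in the spirit of \cite{HKR00}.

\begin{proposition}\label{deflation}
We have $\|\Def f\|\leq q\|f\|$ for all $f\in\cM(A\times C)$.
\end{proposition}

To prove this we want to replace $BC$ by $q$ even cells. A complex orientation
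would allow this. We use a finite substitute for an orientation, whose cost is
negligible in the limit.

\begin{lemma}[Approximate orientations]\label{orient}
Let $V$ be a unitary representation of $A$ containing a trivial summand
$\mathbb{C}^q$. There are finite $A$-spectra $M_d$, positive integers $m_d$, and
$A$-maps
\[
\mu\colon \PP(V)_+\otimes M_d\to M_{d+q}^{\oplus q}\qquad(d\geq0)
\]
such that:
\begin{enumerate}
\item $k_n(M_d)=\chi_H(M_d)=m_d$ for all $H\subseteq A$, and $m_{d+q}/m_d\to1$;
\item $K(n)_*\mu$ is injective on $K(n)_*(\PP(\mathbb{C}^q)_+\otimes M_d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a line $\ell\subseteq V$, let $\gamma_\ell\in\Omega U(V)$ be the loop whose
value at $z\in S^1$ is multiplication by $z$ on $\ell$ and the identity on
$\ell^\perp$. Let $F_d\subseteq\Omega U(V)$ be the space of pointwise products of
$d$ such loops. By a theorem of Mitchell \cite{Mit86} (see also \cite{CM88}),
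multiplication identifies $\bigoplus_dH_*(F_d;\mathbb{Z})$ with the polynomial
ring $\mathbb{Z}[b_0,\dots,b_{v-1}]$ on the standard basis of $H_*(\PP(V))$.
Here $v=\dim V$, and $d$ is the polynomial degree.

Put $M_d=\Sigma^\infty_+F_d$ and $m_d=\binom{d+v-1}{v-1}$. As the homology is
even, $k_n(M_d)=m_d$. The group $U(V)$ acts on $F_d$ by conjugation, and $A$ acts
through a torus $T$. The space $F_d$ is a compact semialgebraic set of matrix
polynomials, so it is a finite CW complex for $T$ and for $A$ \cite{PS02}. Euler
characteristics do not change on passing to $T$-fixed points. So each $F_d^H$ has
the same Euler characteristic as $F_d$, which proves (1).

Choose a line $\ell_0\subseteq\mathbb{C}^q$. For $0\leq i<q$, let the $i$th
component of $\mu$ be induced by
\[
\PP(V)\times F_d\to F_{d+q},\qquad
(\ell,\gamma)\mapsto\gamma_\ell^{\,i}\,\gamma_{\ell_0}^{\,q-i}\,\gamma .
\]
On homology this sends $b_j\otimes y$ to $c_{ij}y$, where $c_{ij}$ is the
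coefficient of $x^j$ in $b(x)^ib_0^{q-i}$ and $b(x)=\sum_j b_jx^j$. The matrix
$(c_{ij})_{0\leq i,j<q}$ is invertible over the field
$\mathbb{F}_p(b_0,\dots,b_{v-1})$, because row operations turn the series
$b(x)^ib_0^{q-i}$ into $(b(x)-b_0)^i=b_1^ix^i+\cdots$. Hence the restriction of
$\mu$ to $\PP(\mathbb{C}^q)_+\otimes M_d$ is injective on mod $p$ homology. The
Atiyah--Hirzebruch spectral sequences collapse by evenness, and (2) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{deflation}]
It suffices to show that $\|\Def\chi(X)\|\leq q\,k_n(X)$ for each finite
$(A\times C)$-spectrum $X$. Tensoring with a complex representation sphere changes
neither side, so we may assume that $X$ is a finite pointed $(A\times C)$-CW
complex. Consider the finite pointed $A$-complexes $Z=X^C$ and $Y=(X/Z)/C$. A
free $C$-orbit in $X$ is fixed by $H\subseteq A$ exactly when its points are fixed
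by some $\Gamma_\varphi$, and then $\varphi$ is unique. So
$\chi_H(Y)=\frac1p\sum_\varphi\bigl(\chi_{\Gamma_\varphi}(X)-\chi_{H\times C}(X)\bigr)$,
which gives
\begin{equation}\label{defX}
\Def\chi(X)=\chi(Y)+q\,\chi(Z).
\end{equation}

Let $\cU$ be a countably infinite sum of copies of $\mathbb{C}[A]$, and let $S$
be its unit sphere, on which $C$ acts by scalars. The fixed points of each
$\Gamma_\varphi$ on $S$ are contractible, so $(X/Z)\wedge S_+\to X/Z$ is an
$(A\times C)$-homotopy equivalence. Taking $C$-orbits gives a cofiber sequence of
pointed $A$-spaces
\[
X\wedge_CS_+\to Y\xrightarrow{\ \delta\ }\Sigma Z\wedge(S/C)_+ .
\]
Nonequivariantly, the first term is $X_{hC}$ and $S/C=BC$. Recall that
$K(n)^*(BC)=K(n)^*[x]/(x^q)$, where $x$ is the Euler class of the standard
character. If $\nu$ denotes the rank of $K(n)_*\delta$, then
\begin{equation}\label{borel}
k_n(Y)+q\,k_n(Z)-2\nu=k_n(X_{hC})\leq q\,k_n(X).
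\end{equation}
To see the inequality (compare \cite{BK23}), let $c$ be the dimension of the
cokernel of $x$ on the finite-dimensional module $K(n)^*(X_{hC})$. The Gysin
sequence gives $2c=k_n(X\wedge_CS^1_+)$. This is at most $2k_n(X)$, since
$X\wedge_CS^1_+$ is a mapping torus. As $x^q=0$, we get
$k_n(X_{hC})\leq qc\leq q\,k_n(X)$.

Now compose $\delta$ with the map induced by $S/C\to\PP(\cU)$. Since $Y$ is
finite, the result factors through an $A$-map
$\delta'\colon Y\to\Sigma Z\wedge\PP(V)_+$, for some finite-dimensional
$V\subseteq\cU$ containing a trivial summand $\mathbb{C}^q$. The $K(n)$-homology
of each of $BC$, $\PP(\mathbb{C}^q)$ and $\PP(V)$ injects into that of
$\PP(\cU)$, and the first two have the same image. Hence $K(n)_*\delta'$ has rank
$\nu$, and its image lies in $K(n)_*(\Sigma Z\wedge\PP(\mathbb{C}^q)_+)$. By
Lemma~\ref{orient}, the composite
\[
Y\otimes M_d\xrightarrow{\delta'\otimes1}\Sigma Z\otimes\PP(V)_+\otimes M_d
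\xrightarrow{1\otimes\mu}\Sigma Z\otimes M_{d+q}^{\oplus q}
\]
has rank $m_d\nu$ on $K(n)$-homology. Its fiber $W_d$ is a finite $A$-spectrum
with
\begin{align*}
\chi(W_d)&=m_d\,\chi(Y)+q\,m_{d+q}\,\chi(Z),\\
k_n(W_d)&=m_d\,k_n(Y)+q\,m_{d+q}\,k_n(Z)-2m_d\nu .
\end{align*}
Divide the inequality $\|\chi(W_d)\|\leq k_n(W_d)$ by $m_d$ and let
$d\to\infty$. By \eqref{defX} and \eqref{borel}, we obtain
$\|\Def\chi(X)\|\leq q\,k_n(X)$.
\end{proof}

\subsection{Odd primes}

A sequence $g\colon\mathbb{Z}_{\geq0}\to\mathbb{R}$ defines functions
$g_N\in\cM(C_p^N)$ by $g_N(H)=g(\operatorname{rank}H)$. By \eqref{def}, we have
$\Def g_{N+1}=(Dg)_N$, where
\begin{equation}\label{D}
(Dg)(j)=p^{j-1}\bigl(g(j)-g(j+1)\bigr)+q\,g(j+1).
\end{equation}
We will apply $D$ to one particular sequence. It comes from Heisenberg actions on
projective spaces, the simplest of which is used in \cite[Sec.~7]{CMNN24} to
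reprove Swan's induction theorem.

\begin{lemma}\label{heis}
The sequence $f(j)=p^{-\binom j2}$ satisfies $\|f_N\|\leq1$ for all $N$.
\end{lemma}

\begin{proof}
Let $A=\mathbb{F}_p^N$. Write each alternating form $\omega$ on $A$ as
$\omega(a,b)=\beta(a,b)-\beta(b,a)$ with $\beta$ bilinear. The operators
$U_ae_b=\zeta_p^{\beta(a,b)}e_{a+b}$ on $\mathbb{C}[A]$ define an action of $A$ on
$P_\omega=\PP(\mathbb{C}[A])$, and $U_aU_b=\zeta_p^{\omega(a,b)}U_bU_a$. If
$\omega|_H\neq0$, then $H$ fixes no line. If $\omega|_H=0$, then $P_\omega^H$ is
the disjoint union of the projectivized joint eigenspaces, and has Euler
characteristic $|A|=k_n((P_\omega)_+)$. The proportion of alternating forms which
vanish on a given subgroup of rank $j$ is $f(j)$. So
$P=\coprod_\omega P_\omega$ satisfies $\chi(P_+)=k_n(P_+)f_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD} for odd $p$]
Consider the statement
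\begin{equation}\tag{$*_r$}
|\chi_A(X)|\leq k_n(X)\quad\text{for all finite $A$-spectra $X$, where } A=C_p^r.
\end{equation}
It is equivalent to the bound $|g(A)|\leq\|g\|$ for all $g\in\cM(A)$. By
Proposition~\ref{smith}, it suffices to show that $(*_{n+2})$ is false. Suppose
that it is true.

We first show that $(*_r)$ implies $(*_{r+1})$ when $r\geq n+2$. Let $X$ be a
finite $(A\times C)$-spectrum, with $A=C_p^r$. By $(*_r)$ and
Proposition~\ref{deflation}, we have $|(\Def\chi(X))(A)|\leq q\,k_n(X)$. By
$(*_r)$ again, $|\chi_{\Gamma_\varphi}(X)|\leq k_n(X)$ for each
$\varphi\colon A\to C$. So \eqref{def} gives
\[
(p^{r-1}-q)\,|\chi_{A\times C}(X)|\leq(p^{r-1}+q)\,k_n(X),
\]
and here $p^{r-1}>q$. Applying this to $X^{\otimes k}$, taking $k$th roots and
letting $k\to\infty$ gives $(*_{r+1})$.

Thus $(*_j)$ holds for all $j\geq n+2$. For the sequence $f$ of
Lemma~\ref{heis}, it follows that
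\begin{equation}\label{bound}
|(D^kf)(j)|\leq\|(D^kf)_j\|\leq q^k\|f_{j+k}\|\leq q^k
\qquad(j\geq n+2,\ k\geq0).
\end{equation}
Now consider sequences which decay faster than every exponential. They include
$f$, and are preserved by $D$. For such a sequence $g$, put
$\sigma(g)=\sum_{j\geq n+2}p^{-j}g(j)$. The first term of \eqref{D} telescopes,
so
\[
\sigma(Dg)=p^{-1}g(n+2)+p^{n+1}\sum_{j\geq n+3}p^{-j}g(j)=pq\,\sigma(g).
\]
Hence $\sigma(D^kf)=(pq)^k\sigma(f)$, where $\sigma(f)>0$. But \eqref{bound}
gives $|\sigma(D^kf)|\leq q^k$. For large $k$ this is a contradiction.
\end{proof}

\begin{remark}[Swan induction for Morava $E$-theory]\label{swan}
By Theorem~\ref{thmD} and \eqref{cells}, every $L_n^{p,f}$-local $\Einf$-ring
satisfies Swan induction for the proper subgroups of $C_p^{n+2}$. It is
conjectured in \cite[Sec.~7.3]{CMNN24} that $E_n$ satisfies Swan induction, in
any finite group, for the abelian subgroups whose $p$-part has rank at most $n+1$
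and whose prime-to-$p$ part is cyclic. The cases $p=2$ and $n=1$ are proved there.
The results of \cite[Sec.~7.1]{CMNN24} reduce the conjecture to the group
$C_p^{n+2}$, so it holds for all $p$ and $n$.
\end{remark}

\end{document}
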